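# Exact reconstruction thresholds at every degree for ferromagnetic Potts models and the Ising model in a field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kesten–Stigum bound $d\lambda^2=1$ is the exact reconstruction threshold, on every regular or Galton–Watson tree, for the ferromagnetic Potts models with $q=3,4$ and for every ferromagnetic two-state chain with $\pi_1\pi_2\ge1/6$. The ranges $q\le4$ and $\pi_1\pi_2\ge 1/6$ are optimal. For two-state chains we also treat arbitrary trees and a range of antiferromagnetic couplings. This gives the exact threshold of the hard-core model on trees of degree 3, 4 and 5. The results locate the glass transition in the dichotomy of Jiang and Lang, and the detection threshold of the assortative block model with at most four communities. No computer calculation is used.

## 1. Introduction

Let $\pi$ be a positive probability vector on $q$ states, and consider a transition matrix
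$$M_{ij}=\lambda\mathbf 1_{i=j}+(1-\lambda)\pi_j,\qquad |\lambda|<1 .$$
The Potts model has $\pi$ uniform, and every ergodic two-state chain has this form. Give the root of a tree a spin with law $\pi$, and propagate it independently along the edges using $M$.

There is *non-reconstruction* if the posterior law of the root, given the spins at depth $n$, converges to $\pi$. Random trees are known to the observer. On a Cayley tree, non-reconstruction is equivalent to extremality of the corresponding Gibbs measure [12, 15].

Jiang and Lang [8] proved that homogeneous Markov states of the ferromagnetic Potts model, with or without a field, are either extremal or *glassy*: their extremal decomposition has no atoms. This leaves the question of where the transition occurs.

### Previous results

The Kesten–Stigum second-moment argument gives reconstruction whenever $\operatorname{br}(T)\lambda^2>1$ [9, 6, 15]. Here $\operatorname{br}(T)$ is the branching number. For a Galton–Watson tree of mean $d>1$, it equals $d$ almost surely on survival [11]. The difficulty is the converse.

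* **Ising model without field.** The bound is sharp on regular trees (Bleher, Ruiz and Zagrebnov [2]) and on general trees (Evans, Kenyon, Peres and Schulman [6]).
* **Potts model.** Mézard and Montanari [13] predicted sharpness for ferromagnetic $q\le4$ from numerical evidence; see also [5, 16]. Sly [18] proved that sharpness fails for $q\ge5$, and that it holds for $q=3$ and sufficiently large $d$. Mossel, Sly and Sohn [14] proved it for $q=3,4$ and sufficiently large $d$, and posed the small-degree case as an open problem.
* **Asymmetric two-state chains.** Borgs, Chayes, Mossel and Roch [3] proved sharpness for sufficiently small asymmetry. Liu and Ning [10] proved it for $\pi_1\pi_2>1/6$ and $d>D(\pi)$. They also showed that it fails on every $d$-ary tree when $\pi_1\pi_2<1/6$. Ricci-Tersenghi, Semerjian and Zdeborová [16] predicted that $1/6$ is the boundary for all degree distributions.
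* **Hard-core model.** Non-matching bounds appear in [4, 12, 17].

### New results

**Theorem 1.** Assume one of the following:

* **(a)** $q\in\{3,4\}$, $\pi$ is uniform, and $\lambda\ge0$;
* **(b)** $q=2$, $\pi_1\pi_2\ge1/6$, and $\lambda\ge0$;
* **(c)** $q=2$, $\pi_1\pi_2\ge2/9$, and $\lambda$ has either sign.

Let $T$ be a Galton–Watson tree with any offspring law of mean $d\in(1,\infty)$, for example the $d$-ary tree. Then almost sure non-reconstruction holds if and only if $d\lambda^2\le1$.

With [18] and [10], this classifies the ferromagnetic Potts and two-state models for which the Kesten–Stigum bound is sharp.

**Theorem 2.** Assume (b) or (c), with all entries of $M$ positive. On any infinite, locally finite tree, there is non-reconstruction if $\operatorname{br}(T)\lambda^2<1$ and reconstruction if $\operatorname{br}(T)\lambda^2>1$.

**Corollary 3.** On the Cayley tree of degree $d+1\ge3$, the following hold.

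1. For $q=3,4$ and $\beta\ge0$, the free Potts state with edge weights $e^{\beta\delta_{ij}}$ is extremal if $e^\beta\le1+q/(\sqrt d-1)$, and glassy otherwise.
2. Consider the ferromagnetic Ising model with spins $\pm1$, inverse temperature $\beta$ and any uniform field. A homogeneous Markov state with magnetization $|\mathfrak m|\le1/\sqrt3$ is extremal if
$$(1-\mathfrak m^2)(e^{4\beta}-1)\le \frac{4\sqrt d}{(\sqrt d-1)^2},$$
and glassy otherwise.
3. For $d=2,3,4$, the homogeneous Markov state of the hard-core model is extremal if and only if the activity is at most $d^{d/2}/(\sqrt d-1)^{d+1}$. These thresholds are $14+10\sqrt2$, $9+21\sqrt3/4$ and $16$.

Part 2 answers the question on the middle state in [8, §4] throughout the range of magnetizations where the Kesten–Stigum bound is sharp.

**Corollary 4.** Consider the symmetric block model with $q\in\{3,4\}$ communities and edge probabilities $c_{\rm in}/n\ge c_{\rm out}/n>0$. Detection is possible if and only if
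$$(c_{\rm in}-c_{\rm out})^2>q\,(c_{\rm in}+(q-1)c_{\rm out}).$$

This was conjectured by Decelle, Krzakala, Moore and Zdeborová [5]. We do not treat antiferromagnetic Potts models, or locate the threshold where the Kesten–Stigum bound is not sharp.

### Method and credit

The $\chi^2$-information contracts by exactly $\lambda^2$ along an edge, but it is not in general subadditive over subtrees. Its use here follows [6, 3, 18]. The symmetrized Kullback–Leibler information, used by Formentin and Külske [7], is additive but does not contract by $\lambda^2$.

The new idea is to use their **maximum**. It contracts by $\lambda^2$ because of a convexity property. It is subadditive in the cases we need, because any excess of $\chi^2$-information is paid for by the gap between the two quantities.

I also recall a 2026 announcement by OpenAI of computer-assisted proofs for the symmetric three- and four-state channels, using restricted classes of posterior laws. I have not been able to confirm it. If that recollection is right, priority for (a) and its consequences belongs there, and our contribution to (a) is a short proof by hand. The two-state and hard-core results concern different channels.

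## 2. Experiments and the fixed point

Write $\langle\cdot\rangle$ for the average under $\pi$. An observation of a spin is described by the posterior density $f=1+x$ with respect to $\pi$. An *experiment* $\mu$ is the law of such a random function $x$. Thus $x\ge-1$, $\langle x\rangle=0$ and $\mathbb Ex=0$. It is *trivial* if $x=0$ almost surely. In case (a), all experiments are taken to be invariant under permutations of the states.

Bayes' rule gives two operations.

* Passing from a child to its parent replaces $x$ by $\lambda x$. Call the new law $\lambda\mu$.
* Combining conditionally independent observations gives $\mu*\nu$. For independent $x\sim\mu$ and $y\sim\nu$, with $w=\langle xy\rangle$,
$$\int\varphi\,d(\mu*\nu)=\mathbb E\Big[(1+w)\,\varphi\Big(\frac{(1+x)(1+y)}{1+w}-1\Big)\Big].$$
The integrand is $0$ when $w=-1$.

Both operations are weakly continuous.

Let $(p_k)$ be the offspring law, and let $\mu_n$ be the experiment of observing the tree and the spins at depth $n$. Then $\mu_{n+1}=\sum_kp_k(\lambda\mu_n)^{*k}$. By the Markov property the posteriors form a backward martingale. Hence $\mu_n$ converges to a solution of
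$$\mu=\sum_kp_k\,\nu^{*k},\qquad \nu=\lambda\mu. \tag{1}$$
For Theorem 1 it suffices to show that every solution of (1) is trivial when $d\lambda^2\le1$.

The quantity $D_{ij}(\mu)=\mathbb E[f_i\log(f_i/f_j)]\in[0,\infty]$ is the Kullback–Leibler divergence between the laws of the observation given spins $i$ and $j$. It is therefore additive under $*$. Define
$$\chi(\mu)=\mathbb E\langle x^2\rangle,\qquad S(\mu)=\mathbb E\langle x\log(1+x)\rangle=\sum_{i,j}\pi_i\pi_jD_{ij}(\mu),\qquad \Phi=\max(\chi,S).$$
Then $S$ is additive and $\chi(\lambda\mu)=\lambda^2\chi(\mu)$.

The function
$$F(t)=\mathbb E\Big\langle x^2\int_0^1\frac{dr}{1+rtx}\Big\rangle$$
is convex on $[0,1]$, with $F(0)=\chi(\mu)$ and $F(t)=S(t\mu)/t^2$. Therefore
$$\Phi(\lambda\mu)\le\lambda^2\Phi(\mu)\qquad(0<\lambda\le1). \tag{2}$$

Call $\nu$ *skewed* if, for $y\sim\nu$,
$$\mathbb E\Big\langle \frac{y^2}{1+y}\Big\rangle\le S(\nu)\le\chi(\nu).$$

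**Lemma 5.** If (1) holds with $0<\lambda<1$ and $d\lambda^2\le1$, then $\nu$ is skewed.

*Proof.* Since $1+y\ge1-\lambda$, we have $S(\nu)<\infty$. Additivity gives $S(\mu)=dS(\nu)$, so $F(1)=d\lambda^2F(\lambda)\le F(\lambda)$. By convexity, $F'(\lambda)\le0$ and $F(\lambda)\le F(0)$. The second inequality says $S(\nu)\le\chi(\nu)$. Differentiating $tF(t)=\int_0^t\mathbb E\langle x^2/(1+rx)\rangle\,dr$ gives
$$\mathbb E\Big\langle \frac{y^2}{1+y}\Big\rangle-S(\nu)=\lambda^3F'(\lambda)\le0 .\qquad\blacksquare$$

The main inequality is the following.

**Proposition 6.** Let $\mu,\nu$ be nontrivial experiments with finite $S$. Suppose either that $q=2$ and $\pi_1\pi_2\ge1/6$, or that we are in case (a) and $\nu$ is skewed. Then
$$\chi(\mu*\nu)<\Phi(\mu)+\Phi(\nu).$$
Consequently $\Phi(\mu*\nu)\le\Phi(\mu)+\Phi(\nu)$.

*Proof of Theorem 1(a),(b) from Proposition 6.* Suppose that $d\lambda^2\le1$ and that (1) has a nontrivial solution. Then $\lambda>0$, and Lemma 5 shows that $\nu$ is skewed. In particular $\Phi(\nu)=\chi(\nu)$.

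By induction, $\Phi(\nu^{*k})\le k\chi(\nu)$ for all $k$, and $\chi(\nu^{*k})<k\chi(\nu)$ for $k\ge2$. Since $d>1$, some $k\ge2$ has $p_k>0$. Thus
$$\chi(\mu)<d\chi(\nu)=d\lambda^2\chi(\mu)\le\chi(\mu),$$
a contradiction. $\blacksquare$

Sections 3–6 prove Proposition 6.

## 3. Reduction to moments

Primed quantities refer to $\nu$. Set
$$m=\frac{\chi(\mu)}{q-1},\qquad R=\Big(\frac{S(\mu)}{\chi(\mu)}-1\Big)_+,$$
so that $\Phi(\mu)=(q-1)m(1+R)$. Finiteness of $S$ makes all posterior densities positive almost surely.

Let $W=f_if_j$ for two fixed distinct states. Then $\mathbb EW=1-m$. In case (a) this follows from symmetry and $\sum_if_i=q$. For two states it is immediate from the formula for $W$ in Section 4.

If $m''$ denotes the value of $m$ for $\mu*\nu$, it follows that
$$1-m''=\mathbb E\frac{WW'}{1+w}.$$
Expanding $1/(1+w)=1-w+w^2/(1+w)$ gives $m+m'-m''=mm'B$, where
$$B=1-M_1+L,\qquad M_j=\frac{\mathbb E[WW'w^j]}{mm'},\qquad L=\frac1{mm'}\,\mathbb E\frac{WW'w^2}{1+w}.$$
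Proposition 6 is thus equivalent to
$$B+\frac R{m'}+\frac{R'}m>0. \tag{3}$$

We use four estimates. First, $1/(1+w)\ge2k-k^2(1+w)$ for every real $k$, so
$$B\ge1-M_1+(2k-k^2)M_2-k^2M_3. \tag{4}$$

Second, Jensen's inequality for the density $3r^2$ on $[0,1]$ gives
$$x\log(1+x)=x^2-\frac{x^3}2+x^4\int_0^1\frac{r^2\,dr}{1+rx}\ \ge\ x^2-\frac{x^3}2+\frac{x^4}{3(1+3x/4)}. \tag{5}$$

Third, for $0\le\theta\le1$ and any function $r$ on the states,
$$\Big\langle\frac{x^4}{1+\theta x}\Big\rangle\ge\big\langle2x^2r-r^2(1+\theta x)\big\rangle. \tag{6}$$
The constant function $r=\langle x^2\rangle$ gives the lower bound $\langle x^2\rangle^2$.

Fourth, in case (a) a skewed experiment satisfies
$$\mathbb E\Big\langle\frac{y^4}{1+y}\Big\rangle\le\frac9{10}\,\mathbb E\langle y^3\rangle. \tag{7}$$
To see this, let $g=1+y\in(0,4]$. The logarithmic mean dominates the geometric mean, so $y\log g\le y^2/\sqrt g$. Hence
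$$2\Big(y\log g-\frac{y^2}g\Big)\le\frac{2y^3}{g(1+\sqrt g)}=\frac{y^3}g-\frac{y^4}{g(1+\sqrt g)^2}\le y^3-\frac{10}9\cdot\frac{y^4}g .$$
The left side has nonnegative average because $\nu$ is skewed, which proves (7).

The moment notation in the next three sections is local to each section.

## 4. Two states

Assume $\pi_1\le\pi_2$. Put $a=\sqrt{\pi_2/\pi_1}$ and $\gamma=a-1/a$, so that $\gamma^2=1/(\pi_1\pi_2)-4$. The function $s=(a,-1/a)$ satisfies $\langle s\rangle=0$ and $s^2=1+\gamma s$.

Write the posterior density as $1+xs$, where now $x\in[-1/a,a]$ is a scalar. Then $m=\mathbb Ex^2$, $w=xy$, and
$$W=P(x):=(1+ax)(1-x/a)=1+\gamma x-x^2.$$
Our hypothesis is $\gamma^2\le2$. It implies $a<2$ and $P\le3/2$.

Write $\hat{\mathbb E}\varphi=\mathbb E[x^2\varphi(x)]/m$, and define
$$\tau=\hat{\mathbb E}x,\qquad u=\gamma-\tau,\qquad p=\hat{\mathbb E}\frac{2P(x)}{2+x^2},\qquad v=\frac1{3m}\,\mathbb E\Big\langle\frac{(xs)^4}{1+3xs/4}\Big\rangle.$$
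Note that $u\in[-1/a,a]$, $p>0$ and $v>0$.

We have $M_1=uu'$. The inequality $1+xy\le(1+x^2/2)(1+y^2/2)$ gives $L\ge pp'$. Together with (5), this yields
$$B\ge1-uu'+pp',\qquad R\ge v-\gamma\tau/2. \tag{8}$$
If $u\le0$ or $u'\le0$, then $uu'\le1$ and $B>0$. So assume $u,u'>0$.

Cauchy–Schwarz with weight $1+ax$ gives $\mathbb E[x^2(1+ax)]\ge a^2m^2$. Therefore
$$mu=am-\frac1a\,\mathbb E[x^2(1+ax)]\le am(1-m)<\frac12,$$
and likewise $m'u'<1/2$. It follows that
$$B+\frac R{m'}+\frac{R'}m>1-uu'+2Ru'+2R'u. \tag{9}$$

**The case $\gamma\le1$.** Since $(1-\gamma)(1+\tau)\ge0$, we have $u\le1-\gamma\tau\le1+2R$, and similarly for $u'$. For positive $u,u'$,
$$uu'-1\le(u-1)_+u'+(u'-1)_+u .$$
So the right side of (9) is nonnegative.

**The case $1\le\gamma\le\sqrt2$.** We claim that
$$u\le\sqrt2\,(1+R-v),\qquad v\ge\tfrac23m,\qquad p\ge1-2R-2v, \tag{10}$$
and likewise for the primed quantities.

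The first bound follows from (8) and
$$1-\frac{\gamma\tau}2-\frac u{\sqrt2}=\Big(1-\frac\gamma{\sqrt2}\Big)\Big(1+\frac\tau{\sqrt2}\Big)\ge0.$$

For the second, Cauchy–Schwarz gives $\mathbb E[x^4/(1+3xs/4)]\ge m^2$ for each value of $s$, and $\langle s^4\rangle=1+\gamma^2\ge2$.

For the third, use $s^2=(1+ts)+(\gamma-t)s$ and $\langle s^2/(1+ts)\rangle=1/P(t)$ to obtain
$$\Big\langle\frac{s^4}{1+ts}\Big\rangle=1+\frac{(\gamma-t)^2}{P(t)}.$$
Taking $t=3x/4$ and using $P\le3/2$, we get
$$4v\ge\hat{\mathbb E}\Big[x^2\Big(\tfrac43+\tfrac89\big(\gamma-\tfrac34x\big)^2\Big)\Big].$$
Moreover,
$$\frac{2+x^2}3+\frac{16}9\Big(\gamma-\frac{3x}4\Big)^2-P(x)=\frac73\Big(x-\frac{11\gamma}{14}\Big)^2+\frac{85\gamma^2-84}{252}>0.$$
Hence $P(x)/(2+x^2)\le\frac13+\frac89(\gamma-\frac34x)^2$, and so
$$p=1+\gamma\tau-\hat{\mathbb E}\Big[x^2\Big(1+\frac{P(x)}{2+x^2}\Big)\Big]\ge1+\gamma\tau-4v\ge1-2R-2v .$$
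This proves (10).

Suppose first that $R+v$ and $R'+v'$ are both at least $1/2$. Then (10) gives $2R\ge u/\sqrt2-1/2$, and similarly for $R'$. The right side of (9) is at least
$$1+(\sqrt2-1)uu'-\frac{u+u'}2\ge\Big(1-\frac u2\Big)\Big(1-\frac{u'}2\Big)>0.$$

Otherwise, at least one of the lower bounds for $p,p'$ in (10) is positive, so $pp'$ is at least their product. By (8) and (10),
$$\begin{aligned}B&\ge1-2(1+R-v)(1+R'-v')+(1-2R-2v)(1-2R'-2v')\\&=2vv'+2RR'-R(4-6v')-R'(4-6v)\\&>-4R(1-m')-4R'(1-m).\end{aligned}$$
Since $4(1-m)\le1/m$ and $4(1-m')\le 1/m'$, inequality (3) follows. $\blacksquare$

## 5. Three states

Write $f_j=1+2\operatorname{Re}(\xi\omega^j)$ for $j=0,1,2$, where $\omega=e^{2\pi i/3}$ and $|\xi|\le1$. By symmetry, $\mathbb E\,\xi^k\bar\xi^l$ is real, and it vanishes unless $k\equiv l\pmod3$. We have $m=\mathbb E|\xi|^2$. Define $\tau,\sigma,\eta,\zeta$ by
$$m\tau=\mathbb E\xi^3,\qquad m\sigma=\mathbb E|\xi|^4,\qquad m(\sigma-\eta)=\mathbb E|\xi|^2\xi^3,\qquad\zeta=\tau-\sigma.$$

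Here $w=\xi\bar\xi'+\bar\xi\xi'$ and $W=f_1f_2=1-\xi-\bar\xi+\xi^2+\bar\xi^2-|\xi|^2$. Multiplying out gives the following table.

| $h$ | $\xi$ | $\xi^2$ | $\xi\bar\xi$ | $\xi^3$ | $\xi^2\bar\xi$ |
|---|---|---|---|---|---|
| $\mathbb E[Wh]/m$ | $\tau-1$ | $-\zeta$ | $1-\sigma$ | $\zeta+\eta$ | $-\eta$ |

Thus
$$\begin{aligned}M_1&=2(1-\tau)(1-\tau'),\\ M_2&=2(1-\sigma)(1-\sigma')+2\zeta\zeta',\\ M_3&=2(\zeta+\eta)(\zeta'+\eta')+6\eta\eta'.\end{aligned}$$
Inequality (4) with $k=1$ becomes
$$B\ge1-8\eta\eta'+2\zeta(1-\tau'-\eta')+2\zeta'(1-\sigma-\eta). \tag{11}$$

Both experiments satisfy
$$m\le\sigma,\qquad0\le\eta\le1-\tau,\qquad2\eta\le1-\sigma. \tag{12}$$
The first inequality is Jensen's. For the middle two, multiply $|\xi|^2-\operatorname{Re}\xi^3\ge0$ by $|\xi|^2$ and by $1-|\xi|^2$, and take expectations. For the last, multiply $f_0f_1f_2=1-3|\xi|^2+2\operatorname{Re}\xi^3\ge0$ by $|\xi|^2$.

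The averages $\langle x^j\rangle$ for $j=2,3,4,5$ are
$$2|\xi|^2,\qquad 2\operatorname{Re}\xi^3,\qquad 6|\xi|^4,\qquad 10|\xi|^2\operatorname{Re}\xi^3.$$
By (5) and (6), $R\ge\frac23\sigma-\frac12\tau\ge-\frac12\zeta$.

For $\nu$, combine (7) with (6), using $\theta=1$ and the two choices $r=\langle y^2\rangle$ and $r=\frac34y^2$. This gives
$$2\sigma'\le\tfrac9{10}\tau',\qquad\tfrac{45}{16}\eta'\le\tfrac9{10}\tau'.$$
So $\zeta'\ge0$ and $\tau'\ge m'$. Also $\eta'\le\frac8{25}(1-\eta')$ by (12), whence $\eta'<1/4$. Since $\eta\le1/2$, we have $8\eta\eta'<1$.

Now (11) and (12) give
$$B>2\zeta(1-\tau'-\eta')\ge-4R(1-m')\ge-R/m',$$
which proves (3). $\blacksquare$

## 6. Four states

Identify the states with the sign vectors $(\epsilon_1,\epsilon_2,\epsilon_3)$ of product $1$, and write $x=\sum_ix_i\epsilon_i$. Then $|x_i|\le1$, $w=\sum_ix_iy_i$, and $\langle x^2\rangle=|x|^2:=\sum_ix_i^2$.

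The law of $(x_1,x_2,x_3)$ is invariant under permuting the coordinates and under changing two signs. So a monomial has mean zero unless its three exponents have the same parity. We have $m=\mathbb Ex_1^2$. Define $\tau,b,\delta,\eta$ by
$$m\tau=\mathbb Ex_1x_2x_3,\quad mb=\mathbb Ex_1^2x_2^2,\quad m(b+\delta)=\mathbb Ex_1^4,\quad m(b-\eta)=\mathbb Ex_1^3x_2x_3,$$
and put $\sigma=b+\delta/3$ and $g=\tau-b$.

### Step 1: the moments $M_j$

Use the two states with $\epsilon_1=1$, so that $W=(1+x_1)^2-(x_2+x_3)^2$. Up to exchanging $x_2$ and $x_3$, the only monomials of degree 1 to 3 that contribute are the following.

| $h$ | $\mathbb E[Wh]/m$ |
|---|---|
| $x_1$ | $2(1-\tau)$ |
| $x_1^2$ | $1-\sigma+4\delta/3$ |
| $x_2^2$ | $1-\sigma-2\delta/3$ |
| $x_2x_3$ | $2g$ |
| $x_1^3$ | $2(\eta+\delta)$ |
| $x_1x_2^2$ | $2\eta$ |
| $x_1x_2x_3$ | $g+\eta$ |

Consequently,
$$\begin{aligned}M_1&=4(1-\tau)(1-\tau'),\\M_2&=3(1-\sigma)(1-\sigma')+\tfrac83\delta\delta'+8gg',\\M_3&=4(\eta+\delta)(\eta'+\delta')+24\eta\eta'+6(g+\eta)(g'+\eta').\end{aligned} \tag{13}$$

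### Step 2: constraints on the moments

Both experiments satisfy
$$\delta\ge0,\qquad \tau^2\le b,\qquad m\le\sigma,\qquad \eta\ge0,\qquad 2\eta+\tfrac23\delta\le1-\sigma. \tag{14}$$
The first three follow from Cauchy–Schwarz, noting that $\mathbb E|x|^4=9m\sigma$. The fourth follows from $(x_2^2+x_3^2)/2\ge x_1x_2x_3$, multiplied by $x_1^2$. For the fifth, the average of the four triple products of values of $f$ is $1-|x|^2+2x_1x_2x_3\ge0$. Multiply this by $x_1^2$ and take expectations.

We have
$$\langle x^3\rangle=6x_1x_2x_3,\qquad\langle x^4\rangle=\sum_ix_i^4+6\sum_{i<j}x_i^2x_j^2,\qquad\langle x^5\rangle=20|x|^2x_1x_2x_3.$$
In particular $\mathbb E\langle x^3\rangle=2\tau\chi(\mu)$. Taking $r=|x|^2$ and $r=(x^2+|x|^2)/2$ in (6) gives
$$\frac1{\chi(\mu)}\,\mathbb E\Big\langle\frac{x^4}{1+\theta x}\Big\rangle\ge\max\{\delta+3b,\ \delta+6b-8\theta(b-\eta)\}. \tag{15}$$

By (5) and (15) with $\theta=3/4$,
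$$R\ge v-\tau,\qquad\text{where } v:=\max\{\sigma,\ \delta/3+2\eta\}. \tag{16}$$
By (14), $0<v\le1$.

Write $t=\tau'$ and $\zeta=t-\sigma'$. By (7) and (15) with $\theta=1$, both $\delta'+3b'$ and $\delta'-2b'+8\eta'$ are at most $\frac95t$. The first of these bounds, and their average with weights $\frac25,\frac35$, give
$$\sigma'\le\tfrac35t,\qquad\delta'+\tfrac{24}5\eta'\le\tfrac95t. \tag{17}$$
Using $t^2\le b'\le\sigma'$ and $\sigma'>0$, we deduce
$$0<t\le\tfrac35,\qquad\eta'\le\tfrac38t,\qquad\zeta\ge\tfrac25t,\qquad0\le g'\le t(1-t). \tag{18}$$

### Step 3: eliminating $\tau$

Let $z=\sqrt{vt}\in(0,1)$ and $k=1-z$. Substitute (13) into the right side of (4). Regard the result as an affine function $H(\tau)$, with $b,\delta,\eta,k$ and all primed quantities held fixed. Its slope is
$$c=4(1-t)+(16k-14k^2)g'-6k^2\eta'.$$
Since $0\le16k-14k^2\le32/7$, the bounds (18) give $c\ge\frac85-\frac{27}{20}>0$. Since $m'\le\sigma'\le\frac35t$, they also give
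$$cm'\le\tfrac{12}{35}\,t(1-t)(7+8t)\le\tfrac{35}{36},$$
the maximum being attained at $t=7/12$. By (16),
$$B\ge H(\tau)=H(v)+c(\tau-v)\ge H(v)-R/m'.$$
It remains to prove that $H(v)>0$.

### Step 4: positivity of $H(v)$

Evaluate the expressions (13) at $\tau=v$. Put $\kappa=v-\sigma\ge0$ and $X=(1-v)(1-t)$. Then $X\le(1-z)^2$, $g=\kappa+\delta/3$ and $g'=\zeta+\delta'/3$. In particular,
$$M_1=4X,\qquad M_2\ge3X.$$

We have $gg'\ge\kappa\zeta+\delta\delta'/9$ and $(1-\sigma)(1-\sigma')=X+\kappa(1-t)+\zeta(1-\sigma)$. Substituting these into (13) gives
$$\begin{aligned}M_2-M_3\ge{}&3X+\kappa\,[\,3(1-t)+2\zeta-6\eta'\,]+3\zeta\,[\,1-\sigma-2\eta\,]\\&-\eta\,(34\eta'+6\delta')-\delta\,(6\eta'+\tfrac{10}9\delta').\end{aligned}$$
The first square bracket is at least $3-\frac{89}{20}t>0$ by (18). The second is nonnegative by (14). By (17),
$$34\eta'+6\delta'\le\tfrac{51}4t,\qquad6\eta'+\tfrac{10}9\delta'\le\tfrac94t.$$
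So the two subtracted terms total at most $\frac94t(6\eta+\delta)\le\frac{27}4tv\le7z^2$. Hence $M_2-M_3\ge3X-7z^2$, and
$$\begin{aligned}H(v)&=1-4X+2k(1-k)M_2+k^2(M_2-M_3)\\&\ge1-X(1+3z^2)-7z^2(1-z)^2\\&\ge z\,\big[\,2-z-10z(1-z)^2\,\big].\end{aligned}$$

For $z\le1/2$, we have $10z(1-z)^2\le\frac{40}{27}<2-z$. For $z\ge1/2$, we have $10z(1-z)^2\le\frac52(1-z)<2-z$. Thus $H(v)>0$, and Proposition 6 is proved. $\blacksquare$

## 7. Negative eigenvalues and the hard-core model

Use $a,\gamma,P$ and the scalar $x$ from Section 4, so that $f_1=1+ax$ and $f_2=1-x/a$. Put $b=a^2$. Nonnegativity of $M$ means $\lambda\ge-1/b$, and equality is the hard-core model. We may assume $\lambda\ne0$.

For $c\in[-1/a,a]$, define
$$g(x)=\frac{1+cx}{P(x)^2},\qquad G(x)=2x^2\int_0^1(1-r)g(rx)\,dr,\qquad\mathcal G(\mu)=\mathbb E\,G(x).$$
The function $g$ is a convex combination of $1/(f_1f_2^2)$ and $1/(f_1^2f_2)$, so it is strictly convex.

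The function $f_1\log(f_1/f_2)-f_1+f_2$ and its derivative vanish at $x=0$, and its second derivative is $(a+1/a)^2/(f_1f_2^2)$. The same holds with the indices exchanged. Hence $\mathcal G$ is a nonnegative linear combination of $D_{12}$ and $D_{21}$, and is additive.

**Finiteness at a fixed point.** Every solution of (1) has $\mathcal G(\nu)<\infty$. If $\lambda>-1/b$, this holds because both densities are bounded away from zero under $\nu$.

If $\lambda=-1/b$, then $f_2\ge1-b^{-2}>0$ under $\nu$, so $f_1/f_2\le C$ for some $C\ge1$. Under $\nu^{*k}$ we then have $f_1/f_2\le C^k$, and hence $f_2\ge C^{-k}$. Since $d<\infty$, $\log f_2$ is integrable under $\mu$. As $f_1(\lambda x)=f_2(x)$, both $\log f_1$ and $\log f_2$ are integrable under $\nu$.

In both cases, therefore,
$$\mathcal G(\mu)=d\,\mathcal G(\lambda\mu)<\infty. \tag{19}$$

**Proof of Theorem 1(c).** The hypothesis says $b\le2$, or equivalently $2\gamma\le a$. Take $c=2\gamma$. Then $g'(0)=0$, so $g\ge g(0)=1$. We claim that
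$$g(\lambda x)<g(x)\qquad\text{for } x\in(-1/a,a)\setminus\{0\}. \tag{20}$$
For $\lambda>0$ this follows from strict convexity. The same is true when $b=1$, because $g$ is then even. In the remaining case $\lambda<0$ and $b>1$, convexity reduces the claim to $\lambda=-1/b$.

Put $h=x/a\in(-1/b,1)$. After clearing positive denominators, $g(x)-g(-x/b)$ becomes
$$\begin{aligned}&\big(1+2(b-1)h\big)\Big(1+\frac hb\Big)^2-\Big(1-\frac{2(b-1)h}b\Big)(1+bh)^2\\&\qquad=\frac{(b^2-1)h^2}{b^2}\,\big[\,4b-b^2-1+2(b^2-b+1)h\,\big].\end{aligned}$$
The bracket is strictly increasing in $h$. At $h=-1/b$ it equals $(2-b)(b^2-1)/b\ge0$. This proves (20).

It follows that $\mathcal G(\lambda\mu)<\lambda^2\mathcal G(\mu)$ whenever $\mu$ is nontrivial and $\mathcal G(\mu)<\infty$. When $d\lambda^2\le1$, equation (19) therefore forces $\mu$ to be trivial. $\blacksquare$

**The hard-core model at small activity.** Suppose $\lambda=-1/b$ with $b>2$, and $d\le4$. Take $c=a$. With $h=x/a$,
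$$\frac{\lambda^2g(\lambda x)}{g(x)}=\frac{(1+bh)(1-h)}{(b+h)^2}<\frac14,$$
because
$$(b+h)^2-4(1+bh)(1-h)=(h-b+2)^2+4bh^2+4(b-2)>0.$$
Again (19) forces $\mu$ to be trivial, so there is non-reconstruction.

## 8. General trees and the corollaries

**Proof of Theorem 2.** Only non-reconstruction needs proof, and we may assume $\lambda\neq0$. Let $\Psi=\Phi$ in case (b), and $\Psi=\mathcal G$ with $c=2\gamma$ in case (c). By (2), Proposition 6 and Section 7,
$$\chi\le\Psi,\qquad\Psi(\mu*\nu)\le\Psi(\mu)+\Psi(\nu),\qquad\Psi(\lambda\mu)\le\lambda^2\Psi(\mu).$$
Let $\mu_0$ be the experiment that reveals the spin. Since $M$ is positive, $C=\lambda^{-2}\Psi(\lambda\mu_0)$ is finite.

Let $\Pi$ be a finite minimal cutset separating the root from infinity and not containing the root. Let $\mu_\Pi$ be the experiment that observes the spins on $\Pi$. Induction towards the root gives
$$\chi(\mu_\Pi)\le C\sum_{v\in\Pi}\lambda^{2|v|}.$$
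If $\operatorname{br}(T)\lambda^2<1$, the right side can be made arbitrarily small, by the definition of the branching number. All sufficiently deep vertices descend from $\Pi$. By the Markov property and Jensen's inequality, observing such a deep level gives $\chi$ at most $\chi(\mu_\Pi)$. $\blacksquare$

**Proof of Corollary 3.** If $\mu$ is the limiting experiment on the $d$-ary tree, the one on the Cayley tree is $(\lambda\mu)^{*(d+1)}$. So the two trees have the same threshold. In parts 1 and 2, a non-extremal state is glassy by [8, Theorems 1 and 2]. It remains to translate the condition $d\lambda^2\le1$.

1. For the Potts model, $\lambda=(e^\beta-1)/(e^\beta+q-1)$.

2. For the Ising model, $\pi_1\pi_2=(1-\mathfrak m^2)/4$ and $e^{4\beta}=M_{11}M_{22}/(M_{12}M_{21})$. Hence
$$(1-\mathfrak m^2)(e^{4\beta}-1)=\frac{4\lambda}{(1-\lambda)^2},$$
and the right side is increasing in $\lambda$.

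3. Write the activity as $\rho(1+\rho)^d$ with $\rho>0$. A child of a vacant vertex is occupied with probability $\rho/(1+\rho)$, so $\lambda=-1/b=-\rho/(1+\rho)$. Thus $d\lambda^2\le1$ means $\rho\le1/(\sqrt d-1)$. Theorem 1(c) covers $\rho\ge1$, and the last paragraph of Section 7 covers $\rho<1$. $\blacksquare$

**Proof of Corollary 4.** Put $d=(c_{\rm in}+(q-1)c_{\rm out})/q$ and $\lambda=(c_{\rm in}-c_{\rm out})/(qd)$. Mossel, Sly and Sohn [14, §2.1] proved that non-reconstruction on the Poisson$(d)$ tree implies that detection is impossible. Theorem 1(a) gives non-reconstruction when $d>1$ and $d\lambda^2\le1$. For $d\le1$ it holds because the tree is almost surely finite. For $d\lambda^2>1$, Abbe and Sandon [1] proved that detection is possible in polynomial time. $\blacksquare$
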